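\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bQ{\mathbb Q}
\def\bZ{\mathbb Z}\def\bP{\mathbb P}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\Aut{\mathrm{Aut}}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}\def\Sym{\mathrm{Sym}}\def\Null{\mathrm{Null}}
\def\e{\varepsilon}

\begin{document}

\title{Kazhdan groups acting on K\"ahler threefolds}
\author{Claude}
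\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the question \emph{how can a group with Kazhdan's property (T) act holomorphically on a compact K\"ahler threefold?} Either a subgroup of finite index acts through the identity component of the automorphism group, or the threefold is a blow-up of a cyclic quotient of an abelian variety isogenous to the cube of an elliptic curve, and the action is affine. This was known for lattices in simple Lie groups of higher rank, by work of Cantat and Zeghib based on superrigidity.

In place of superrigidity we use a semistability theorem for equivariant sheaves. As an application, exactly one simply connected Calabi--Yau threefold has an infinite Kazhdan group of automorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Objective}

Our aim is to classify the holomorphic actions of Kazhdan groups on compact K\"ahler manifolds of dimension three, modulo those that come from connected Lie groups. The problem belongs to the Zimmer program \cite{Fis}, according to which the actions of a rigid group in low dimension should all have an algebraic origin. Most results in this program concern lattices of higher rank. Here the only hypothesis on the group is property (T).

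Let $X$ be a connected compact K\"ahler threefold, and let $\Gamma\subset\Aut(X)$ be a \emph{Kazhdan group}; that is, $\Gamma$ has property (T) as a discrete group. If $\Gamma$ acts on $H^{1,1}(X,\bR)$ through a finite group, then a subgroup of finite index lies in the identity component $\Aut^0(X)$, by the theorem of Fujiki and Lieberman (\S\ref{A:aut}). The case to be understood is therefore
\begin{equation}\label{E:star}
 \hbox{\emph{$\Gamma\subset\Aut(X)$ is Kazhdan, with infinite image in $\GL(H^{1,1}(X,\bR))$.}}
\end{equation}

\subsection{Definitions}

\subsubsection{Kummer examples}
Let $T$ be an abelian threefold isogenous to $E^3$, with $E$ an elliptic curve. Suppose that the group $\mu_m$ of $m$-th roots of unity acts on $T$ by scalar multiplication, where $m\in\{1,2,3,4,6\}$. Let $\Sigma\subset T/\mu_m$ be a finite set of images of torsion points, containing all the singular points. The blow-up $X$ of $T/\mu_m$ along $\Sigma$ is smooth, and we call it a \emph{Kummer threefold}. We say that $\Gamma\subset\Aut(X)$ is a \emph{Kummer example} if each of its elements is induced by an affine transformation of $T$.

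\subsubsection{Null classes}
Write $H=H^{1,1}(X,\bR)$. The group $\Gamma$ acts on cohomology by push-forward, and products of classes are cup products. A class in $H$ is \emph{nef} if it is a limit of K\"ahler classes, and a nef class $a$ is \emph{big} if $a^3>0$. A \emph{null class} is a nonzero nef class $u$ such that $u^2=0$ in $H^{2,2}(X,\bR)$. A point or an irreducible subvariety is \emph{periodic} if its $\Gamma$--orbit is finite.

\subsection{Motivation}

In dimension two the answer is due to Cantat \cite{Can11}, who treats bimeromorphic actions as well. The intersection form of a surface is Lorentzian, and a Kazhdan group has bounded orbits in real hyperbolic space. So the analog of \eqref{E:star} never holds for surfaces.

In dimension three the intersection form is cubic, and $\SL_3(\bZ)$ acts on $E^3$. Following \cite{Can04}, Cantat and Zeghib \cite{CZ09,CZ12} proved that \eqref{E:star} forces a Kummer example when $\Gamma$ is a lattice in a simple Lie group of rank at least two. They use Margulis superrigidity to extend the action on cohomology to the Lie group, and deduce the vanishing of Chern classes from its representation theory. Related results concern abelian groups of maximal rank \cite{DS,Zha,Zho}, and arbitrary groups acting on minimal projective threefolds \cite{CWZ}.

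An abstract Kazhdan group has no ambient Lie group. The Zariski closure of its action on $H$ might be non-reductive, or a rank one group such as $\mathrm{Sp}(n,1)$. In the latter case $H$ can carry invariant quadratic forms that are not Lorentzian, and invariant theory does not prevent $x\mapsto K_X\cdot x^2$ from being one of them. Excluding this possibility is the main work of the paper.

\subsection{The classification}

\begin{theorem}\label{T:main}
Let $\Gamma$ be a Kazhdan group of automorphisms of a compact K\"ahler threefold $X$. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] A subgroup of finite index in $\Gamma$ is contained in $\Aut^0(X)$.
\item[(b)] The manifold $X$ is a Kummer threefold, $\Gamma$ is a Kummer example, and the linear parts of the lifts of $\Gamma$ to $T$ form a group whose Zariski closure contains $\SL_3(\bC)$.
\end{enumerate}
Conversely, every Kummer threefold carries a Kazhdan group as in \emph{(b)}.
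\end{theorem}

\noindent Theorem \ref{T:main} is proved in \S\ref{S:main}. It restricts both the group and the manifold.

\begin{corollary}\label{C:group}
If \eqref{E:star} holds, then $X$ is projective. Moreover, a subgroup of finite index in $\Gamma$ has a homomorphism to $\SL_3(\cO_k)$ with abelian kernel and with image Zariski dense in $\SL_3(\bC)$. Here $\cO_k$ is the ring of integers of $k=\bQ$ or of an imaginary quadratic field $k$.
\end{corollary}

\begin{corollary}\label{C:CY}
Let $X$ be a simply connected compact K\"ahler threefold with trivial canonical bundle. Then $\Aut(X)$ contains an infinite Kazhdan group if and only if $X$ is Beauville's threefold \cite{Bea}, the blow-up of $E^3/\mu_3$ at its $27$ singular points, where $E=\bC/\bZ[e^{2\pi i/3}]$.
\end{corollary}

\noindent The corollaries are proved in \S\ref{S:cor}.

\subsection{The orbifold model and its canonical class}

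The proof has two stages. The first contracts the periodic subvarieties.

\begin{theorem}\label{T:model}
Assume \eqref{E:star}. The periodic surfaces of $X$ are finitely many disjoint copies of $\bP^2$, with normal bundles $\cO(-k)$, $k\ge1$. They are contracted to points of type $\bC^3/\mu_k$ by a $\Gamma$--equivariant morphism $\pi:X\to Y$ onto a compact K\"ahler orbifold, which is projective if $X$ is. For every null class $u$, some finite sum of elements of $\Gamma u$ is the pull-back of a K\"ahler class on $Y$.
\end{theorem}

\noindent Theorem \ref{T:model} is proved in \S\ref{S:model}. We identify $H^2(Y,\bR)$ with its image in $H^2(X,\bR)$, and write $K$ for the canonical class of $Y$. In Lemma \ref{L:v} we choose a null class $v$ that is expanded by an element of $\Gamma$. The second stage is

\begin{theorem}\label{T:K}
Assume \eqref{E:star}. Then $K\cdot a^2=0$ for every finite sum $a$ of elements of $\Gamma v$.
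\end{theorem}

\noindent Theorem \ref{T:K} is proved in \S\ref{S:K}. The difficult case is that $Y$ is projective and $K$ is not nef. One cannot simply run the minimal model program, because a flipping curve may have infinite orbit. Instead we use the quadratic form $K\cdot x^2$ to normalize the slopes of subsheaves. If the theorem fails, the normalized slopes show that an equivariant sheaf either has an invariant subsheaf or is semistable (Theorem \ref{T:ss}). This makes the tangent sheaf projectively flat, which is incompatible with a flipping curve.

\subsection{Examples}

\begin{example}
The groups $\SL_4(\bZ)$ and $\mathrm{Sp}_4(\bZ)$ act on $\bP^3$, and the second also acts on the smooth quadric. These actions fall under Theorem \ref{T:main}(a).
\end{example}

\begin{example}
Choose a subgroup $\bZ^n\subset E$. The Kazhdan group $\SL_3(\bZ)\ltimes(\bZ^n)^3$ acts faithfully on $E^3$. So the kernel in Corollary \ref{C:group} may have arbitrarily large rank.
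\end{example}

\begin{example}
For $E$ as in Corollary \ref{C:CY}, the blow-up of $E^3/\mu_6$ at its singular points is rational \cite{OT}. Thus rationally connected threefolds do occur in Theorem \ref{T:main}(b).
\end{example}

\subsection{Technical remarks}\label{S:tech}

\begin{enumerate}
\item[(i)] Property (T) enters only through the statements (T1)--(T3) of \S\ref{A:T}.
\item[(ii)] Condition \eqref{E:star} passes to subgroups of finite index, and these have the same model $Y$. We write $\Gamma^\circ$ for the subgroup that maps to the identity component of the Zariski closure of $\Gamma$ in $\GL(H)$. A $\Gamma^\circ$--orbit in $H$ is Zariski irreducible. So if it is covered by finitely many linear subspaces, then it lies in one of them.
\item[(iii)] The contraction of periodic planes in \S\ref{S:per} and the use of Yau's theorem in \S\ref{S:torus} follow the plan of \cite{CZ09,CZ12}. The proportionality argument in Lemma \ref{L:big} is that of Dinh and Sibony \cite{DS}. Lesieutre \cite{Les} restricts eigenclasses to the surfaces produced by extremal contractions, as we do in Lemma \ref{L:small}; he also identified flips as the obstacle to that method. Lemma \ref{L:dense} is a version of a standard argument on proximal elements, cf.~\cite{Ben}.
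\end{enumerate}
The published results that we use are collected in the appendix. From now until \S\ref{S:main} we assume \eqref{E:star}.

\section{Null classes}

In this section we show that null classes exist, and that the orbit of any one of them generates a big class. For $b\in H$ set $Q_b(x,y)=b\cdot x\cdot y$. Fix a K\"ahler class $\omega$. Let $\rho(\gamma)$ be the spectral radius of $\gamma\in\Gamma$ on $H$. By duality, the spectral radius of $\gamma$ on $H^{2,2}(X,\bR)$ is $\rho(\gamma^{-1})$.

\subsection{An expanded null class}

\begin{lemma}\label{L:v}
There are $f\in\Gamma$ and a null class $v$ such that
\[
 fv=\lambda v,\qquad \lambda=\rho(f)\ge\rho(f^{-1}),\qquad\lambda>1 .
\]
If $X$ is projective, we may take $v\in N^1(X)_\bR$.
\end{lemma}

\begin{proof}
Suppose that $\rho(\gamma)\le1$ for all $\gamma$. If $\sigma\in H^{2,0}$ is an eigenvector of $\gamma$ with eigenvalue $\alpha$, then $\sigma\bar\sigma\in H^{2,2}$ is nonzero and has eigenvalue $|\alpha|^2$. Hence all eigenvalues on $H^2(X,\bC)$ have modulus at most one. The traces are integers, so they take finitely many values. The trace is therefore constant on the identity component of the Zariski closure of $\Gamma$ in $\GL(H^2(X,\bC))$, and this component is unipotent. By (T1) the image of $\Gamma$ is finite, contradicting \eqref{E:star}.

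So some $f$ has $\lambda=\rho(f)>1$. Replacing $f$ by its inverse if necessary, we have $\rho(f)\ge\rho(f^{-1})$. There is a nef class $v\ne0$ with $fv=\lambda v$ (\S\ref{A:pos}). Since $\lambda^2>\rho(f^{-1})$, we have $v^2=0$. If $X$ is projective, then $N^1(X)_\bR$ meets the K\"ahler cone, so every automorphism has the same spectral radius on $N^1(X)_\bR$ as on $H$. We may then find $v$ in $N^1(X)_\bR$.
\end{proof}

We fix $f$, $v$ and $\lambda$ for the rest of the paper, with $v\in N^1(X)_\bR$ when $X$ is projective. Since $\lambda\ne1$,
\begin{equation}\label{E:lin}
 \hbox{\emph{every $\Gamma$--invariant linear form vanishes on $\Gamma v$.}}
\end{equation}

\subsection{Invariant classes}

\begin{lemma}\label{L:fixed}
If $P\in H$ is modified nef \emph{(\S\ref{A:pos})} and $\Gamma$--invariant, then $P\cdot v=0$. No nonzero nef class is $\Gamma$--invariant.
\end{lemma}

\begin{proof}
The form $Q_P$ is invariant and has at most one positive eigenvalue. So the induced form on $H/\ker Q_P$ is negative definite or Lorentzian. In both cases $\Gamma$ acts on this quotient through a relatively compact group; in the second case this is (T3). Hence $v\in\ker Q_P$, which means that $P\cdot v=0$.

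If $P$ is nef and nonzero, then $Q_\omega(P,v)=0$ forces $P$ and $v$ to be proportional. This is impossible, as $\lambda>1$.
\end{proof}

\subsection{Orbits of null classes}

\begin{lemma}\label{L:big}
If $u$ is a null class, then there are $x,y,z\in\Gamma u$ with $x\cdot y\cdot z>0$. In particular, $x+y+z$ is big.
\end{lemma}

\begin{proof}
Suppose that all such products vanish, and let $W$ be the span of $\Gamma u$. By (T1), a class that spans an invariant ray is invariant. So $\dim W\ge2$, by Lemma \ref{L:fixed}. For $x,y\in\Gamma u$, either $x$ and $y$ are proportional and $xy=0$, or else $Q_\omega(x,y)>0$.

Let $x,y,z\in\Gamma u$. The form $Q_x$ vanishes identically on the span of $y$ and $z$. It has at most one positive eigenvalue, so $y$ and $z$ are linearly dependent modulo $\ker Q_x$. That is, $xy$ and $xz$ are linearly dependent. Now let $xy$ and $zw$ be two nonzero products of elements of $\Gamma u$. One of $xz$, $xw$ is nonzero, and it is proportional to both $xy$ and $zw$. Thus all nonzero products are positive multiples of one class $C\in H^{2,2}(X,\bR)$.

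The ray through $C$ is invariant, so $C$ is invariant. On $W$ we have
\[
 xy=\frac{Q_\omega(x,y)}{C\cdot\omega}\,C ,
\]
so $Q_\omega|_W$ is invariant. It is Lorentzian, since $W$ contains a vector of positive square. By (T3), the closure of $\Gamma$ in $\GL(W)$ is compact. The average of $u$ over this compact group is a nonzero invariant nef class, contradicting Lemma \ref{L:fixed}.
\end{proof}

\section{Periodic subvarieties}\label{S:per}

Near a periodic point the group is as large as it can be. We deduce that the only periodic subvarieties of positive dimension, other than $X$, are contractible planes, and we prove Theorem \ref{T:model}.

\subsection{Periodic points}

\begin{lemma}\label{L:germ}
Let $G$ be an infinite Kazhdan group of germs of biholomorphisms of $(\bC^3,0)$. Then the Zariski closure of its group of linear parts contains $\SL_3(\bC)$.
\end{lemma}

\begin{proof}
Passing to a subgroup of finite index, we may assume that the Zariski closure is connected. A maximal connected semisimple subgroup of it is trivial, of type $A_1$, or equal to $\SL_3(\bC)$. In the second case $G$ maps onto a Zariski dense subgroup of $\PGL_2(\bC)$, contradicting (T2).

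In the first case the linear parts form a solvable group, which is finite by (T1), and hence trivial. For each $j$, the $j$--jets tangent to the identity form a torsion-free nilpotent group. By (T1), $G$ has trivial image in all of these groups. So $G$ is trivial, a contradiction.
\end{proof}

\subsection{Periodic curves and surfaces}

\begin{proposition}\label{P:per}
There are no periodic curves. The periodic surfaces are finite in number and pairwise disjoint. Each is isomorphic to $\bP^2$, with normal bundle $\cO(-k)$ for some $k\ge1$.
\end{proposition}

\begin{proof}
The stabilizer of a periodic curve acts on its normalization through a finite group, by (T1) and (T2). So a subgroup of finite index in $\Gamma$ fixes a smooth point of the curve and preserves the tangent line there. This contradicts Lemma \ref{L:germ}.

Let $S$ be a periodic surface. It contains no periodic point. Indeed, at such a point the leading term of a local equation of $S$ would be a nonconstant $\SL_3(\bC)$--invariant polynomial, by Lemma \ref{L:germ}. Hence $S$ has no nonempty proper analytic subset with finite $\Gamma$--orbit. In particular, $S$ is smooth and is disjoint from every other periodic surface.

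By \S\S\ref{A:T}--\ref{A:aut}, a subgroup of finite index in $\Gamma$ acts on $S$ through $\Aut^0(S)$. By (T1), a smaller subgroup of finite index acts through the linear part $L$ of $\Aut^0(S)$. An $L$--orbit of minimal dimension is a closed analytic subset, so it equals $S$. Thus $S$ is $\bP^2$ or $\bP^1\times\bP^1$. In the second case every point of $S$ would be periodic, by (T2). So $S\cong\bP^2$.

A null class restricts to a class of square zero on $\bP^2$, hence to zero. So the big class $a$ of Lemma \ref{L:big} vanishes on every periodic surface. These surfaces therefore lie in the proper analytic subset $\Null(a)$ (\S\ref{A:pos}), and are finite in number. If the normal bundle of $S$ were $\cO(d)$ with $d\ge0$, it would be globally generated with $H^1=0$. The deformations of $S$ would then cover an open set. This is impossible, since they all lie in $\Null(a)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:model}}\label{S:model}

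Let $Z$ be the union of the periodic surfaces. By Grauert's theorem (\S\ref{A:orb}), a neighborhood of each component is isomorphic to a neighborhood of the zero section of $\cO_{\bP^2}(-k)$. The total space of this bundle is the blow-up of $\bC^3/\mu_k$ at the origin. This gives the contraction $\pi:X\to Y$, and $\Gamma$ acts on $Y$. The space $H^2(Y,\bR)$ consists of the classes on $X$ that vanish on $Z$, and it restricts isomorphically onto $H^2(X\setminus Z,\bR)$.

\begin{lemma}\label{L:kahler}
If $a$ is nef and big, and $\Null(a)=Z$, then $a$ is a K\"ahler class on $Y$.
\end{lemma}

\begin{proof}
The class $a$ has square zero on each component of $Z$, so it vanishes there. It contains a current whose restriction $\eta$ to $X\setminus Z$ is a K\"ahler form (\S\ref{A:pos}). Let $B\subset\bC^3$ be a small ball uniformizing $Y$ at a point of $\pi(Z)$. The pull-back of $\eta$ extends across $0$ as a closed positive current \cite{Har}. So it equals $dd^c\varphi$ for a $\mu_k$--invariant plurisubharmonic function $\varphi$, which is smooth away from $0$.

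Let $\chi$ be a radial cut-off function equal to $1$ near $0$. For small $\e>0$, the function $\varphi+\e\chi\log|z|$ is strictly plurisubharmonic on $B\setminus\{0\}$ and tends to $-\infty$ at $0$. Take its regularized maximum with $|z|^2-M$, where $M\gg0$. The result is smooth, invariant and strictly plurisubharmonic on $B$, and equals $\varphi$ near $\partial B$. We obtain an orbifold K\"ahler form on $Y$ which is cohomologous to $\eta$ on $X\setminus Z$. Its class is $a$.
\end{proof}

Let $u$ be a null class. By Lemma \ref{L:big}, some finite sums of elements of $\Gamma u$ are big. Choose such a sum $a$ with $\Null(a)$ minimal. For $\gamma\in\Gamma$ we have
\[
 \Null(a+\gamma a)\subset\Null(a)\cap\gamma\,\Null(a).
\]
By minimality, $\Null(a)$ is $\Gamma$--invariant. Its components are periodic and of positive dimension, so $\Null(a)\subset Z$. The opposite inclusion holds because $a|_Z=0$. So $a$ is a K\"ahler class on $Y$.

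Finally, suppose that $h$ is an ample divisor on $X$. There are positive rational numbers $c_i$ such that $h'=h+\sum c_iS_i$ vanishes on each component $S_i$ of $Z$. Then $h'$ is nef, and $(h')^{\dim V}\cdot V\ge h^{\dim V}\cdot V>0$ for every subvariety $V\not\subset Z$. By Lemma \ref{L:kahler}, $h'$ is a rational K\"ahler class on $Y$. Hence $Y$ is projective \cite{Bai}. \qed

\section{Semistability of equivariant sheaves}\label{S:ss}

In this section $X$ is projective. Then $Y$ is a projective, $\bQ$--factorial, klt threefold. Set $N=N^1(Y)_\bR$, and consider the invariant symmetric form
\[
 q(x,y)=K\cdot x\cdot y\qquad(x,y\in N).
\]
We draw consequences from the hypothesis
\begin{equation}\label{E:hyp}
 \hbox{\emph{the linear form $q(v,\cdot)$ is not zero,}}
\end{equation}
which will be refuted in \S\ref{S:can}. Call a $\Gamma$--equivariant reflexive sheaf $\cE$ on $Y$ \emph{irreducible} if $0$ and $\cE$ are its only $\Gamma$--invariant saturated subsheaves.

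\begin{theorem}\label{T:ss}
Assume \eqref{E:hyp}. There is an ample class $a\in N$, which is a finite sum of elements of $\Gamma v$, such that every irreducible equivariant reflexive sheaf is $a$--semistable.
\end{theorem}

\begin{corollary}\label{C:flat}
Assume \eqref{E:hyp}. Then every irreducible equivariant reflexive sheaf is locally free and projectively flat on the smooth locus $Y_{\mathrm{reg}}$.
\end{corollary}

\noindent These are proved in \S\ref{S:prfss} and \S\ref{S:prfflat}. We assume \eqref{E:hyp} throughout the section.

\subsection{Axes}

An endomorphism of $N$ is \emph{proximal} if it has a simple eigenvalue whose modulus exceeds that of every other eigenvalue. If $g\in\Gamma$ is proximal, then that eigenvalue is $\rho(g)>1$, and its eigenline is spanned by a nef class.

\begin{definition}
A pair $(u,u')$ of nef classes is an \emph{axis} of $g\in\Gamma$ if $g$ and $g^{-1}$ are proximal, with dominant eigenvectors $u$ and $u'$ respectively, and $q(u,u')\ne0$. Let $\Lambda\subset N$ be the set of classes that occur in some axis, and set
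\[
 \cP=\{(u,w)\in\Lambda\times\Lambda\ |\ q(u,w)\ne0\}.
\]
\end{definition}

Both $\Lambda$ and $\cP$ are $\Gamma$--invariant. Let $(u,u')$ be an axis of $g$. The invariance of $q$ gives $\rho(g)=\rho(g^{-1})$. As in Lemma \ref{L:v}, it follows that $u$ and $u'$ are null classes. The form $q(u',\cdot)$ is a dominant eigenvector of the transpose of $g$, and $q(u,\cdot)$ is one for $g^{-1}$. Therefore, as $n\to+\infty$,
\begin{equation}\label{E:lim}
 \frac{g^nx}{\rho(g)^n}\longrightarrow\frac{q(u',x)}{q(u,u')}\,u,\qquad
 \frac{g^{-n}x}{\rho(g)^n}\longrightarrow\frac{q(u,x)}{q(u,u')}\,u'.
\end{equation}
If $x$ is nef, so are the limits. Thus the nonzero linear form $q(u,\cdot)$ does not change sign on the nef cone, and
\begin{equation}\label{E:amp}
 q(u,b)\ne0\quad\hbox{for all $u\in\Lambda$ and all ample $b\in N$.}
\end{equation}
Theorem \ref{T:model}, applied to $\Gamma^\circ$, now shows that
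\begin{equation}\label{E:gen}
 q(u,\Gamma^\circ w)\ne\{0\}\quad\hbox{for all $u\in\Lambda$ and all null classes $w\in N$.}
\end{equation}

\begin{lemma}\label{L:vL}
The class $v$ belongs to $\Lambda$.
\end{lemma}

\begin{proof}
We have $q(v,f^{-1}x)=\lambda\,q(v,x)$. By \eqref{E:hyp}, $\lambda$ is an eigenvalue of $f^{-1}$, so that $\rho(f^{-1})=\lambda$. Let $N^+\subset N$ be the real subspace given by the generalized eigenspaces of $f$ with eigenvalues of modulus greater than $\sqrt\lambda$. The spectral radius of $f$ on $H^{2,2}$ is $\lambda$, so the product of any two elements of $N^+$ vanishes. Thus $N^+$ is totally isotropic for $Q_\omega$, and $\dim N^+=1$. Hence $f$ is proximal.

The same argument applies to $f^{-1}$; let $v'$ be a nef dominant eigenvector. Since $q(v,\cdot)$ is a dominant eigenvector of the transpose of $f^{-1}$, it does not vanish at $v'$. So $(v,v')$ is an axis.
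\end{proof}

\begin{lemma}\label{L:dense}
The axes are dense in $\cP$.
\end{lemma}

\begin{proof}
Let $(u,w)\in\cP$. Choose $g,h\in\Gamma$ with axes $(u,u')$ and $(w,w')$. By \eqref{E:gen} there is $\gamma\in\Gamma$ such that
\[
 c=\frac{q(u',\gamma w')}{q(u,u')\,q(w,w')}\ne0 .
\]
Set $k_n=g^n\gamma h^{-n}$ and $t_n=\rho(g)^{-n}\rho(h)^{-n}$. By \eqref{E:lim},
\[
 t_nk_nx\longrightarrow c\,q(w,x)\,u,\qquad
 t_nk_n^{-1}x\longrightarrow c\,q(u,x)\,w .
\]
Both limit operators have rank one and trace $c\,q(u,w)\ne0$, so they are proximal. Proximality is an open condition, and the dominant eigenline varies continuously. So for large $n$ the elements $k_n^{\pm1}$ are proximal, and we can choose nef dominant eigenvectors $u_n\to u$ and $w_n\to w$. For large $n$ we have $q(u_n,w_n)\ne0$, so $(u_n,w_n)$ is an axis.
\end{proof}

\begin{lemma}\label{L:unif}
Fix an ample class $b\in N$ and a norm on $N$. There is $c>0$ such that $|q(u,b)|\ge c\,\|u\|$ for all $u\in\Lambda$.
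\end{lemma}

\begin{proof}
Otherwise some limit $u$ of unit vectors of $\Lambda$ satisfies $q(u,b)=0$. This $u$ is a null class, and $q(u,\cdot)$ does not change sign on the nef cone. Since $b$ is an interior point of that cone, $u\in\ker q$. Then $\Gamma u\subset\ker q$. This contradicts \eqref{E:gen}, because $v\in\Lambda$.
\end{proof}

\subsection{Normalized degrees}

Let $\cE$ be an equivariant reflexive sheaf of rank $e$. For a saturated subsheaf $\cF\subset\cE$, and nef classes $u,w\in N$ with $q(u,w)\ne0$, define
\[
 \xi(\cF)=c_1(\cF)-\frac{\mathrm{rk}\,\cF}{e}\,c_1(\cE),\qquad
 d_{u,w}(\cF)=\frac{\xi(\cF)\cdot u\cdot w}{|q(u,w)|}.
\]
This number is symmetric in $u$ and $w$, and depends only on their rays. Moreover, $d_{\gamma u,\gamma w}(\gamma\cF)=d_{u,w}(\cF)$. Since the curve class $uw$ is nonnegative on effective divisors,
\begin{equation}\label{E:super}
 d_{u,w}(\cF\cap\cG)+d_{u,w}\big((\cF+\cG)^{\mathrm{sat}}\big)\ \ge\ d_{u,w}(\cF)+d_{u,w}(\cG).
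\end{equation}
The point of the normalization is that the degree of a $g$--invariant subsheaf depends on only one end of the axis of $g$.

\begin{lemma}\label{L:end}
Let $(u,u')$ be an axis of $g$, and suppose that $g\cF=\cF$. Then $d_{u,w}(\cF)=d_{u,u'}(\cF)$ for every nef class $w$ with $q(u,w)\ne0$.
\end{lemma}

\begin{proof}
The class $\xi=\xi(\cF)$ is fixed by $g$. Applying $g^{-n}$ and using \eqref{E:lim}, we find
\[
 \xi\cdot u\cdot w\ =\ \xi\cdot u\cdot\frac{g^{-n}w}{\rho(g)^n}\ \longrightarrow\ \frac{q(u,w)}{q(u,u')}\;\xi\cdot u\cdot u'.
\]
The ratio $q(u,w)/q(u,u')$ is positive because $w$ is nef.
\end{proof}

\begin{lemma}\label{L:bdd}
The numbers $d_{u,w}(\cF)$, for $(u,w)\in\cP$ and $\cF\subset\cE$ saturated, are bounded above.
\end{lemma}

\begin{proof}
By Lemma \ref{L:dense}, it suffices to find a uniform bound when $(u,w)$ is an axis of some $g$. The movable class $uw$ is then fixed by $g$. So $g$ preserves the Harder--Narasimhan filtration of $\cE$ with respect to $uw$ (\S\ref{A:sheaf}). The maximum of $d_{u,w}$ is attained at a term $\cF$ of this filtration. Fix an ample class $b$. Lemma \ref{L:end} and \eqref{E:amp} give
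\[
 d_{u,w}(\cF)=\frac{\xi(\cF)\cdot u\cdot b}{|q(u,b)|}.
\]
By \S\ref{A:sheaf}, the numerator is at most $D\cdot u\cdot b$ for an ample class $D$ depending only on $\cE$. Now apply Lemma \ref{L:unif}.
\end{proof}

\subsection{Proof of Theorem \ref{T:ss}}\label{S:prfss}

\emph{Step 1.} We construct $a$. Let $W$ be the span of $\Gamma^\circ v$. By \eqref{E:gen} and \S\ref{S:tech}(ii), we can choose successively $v_1,\ldots,v_s\in\Gamma^\circ v$ forming a basis of $W$, with $q(v_i,v_j)\ne0$ for $i\ne j$. Set $a=\sum v_i$. By Theorem \ref{T:model}, $W$ contains an ample class $b$. For $M\gg0$ the class $Ma-b$ is a positive combination of the $v_i$, hence nef. So $a$ is ample, and
\begin{equation}\label{E:a2}
 a^2=\sum_{i\ne j}v_iv_j,\qquad(v_i,v_j)\in\cP .
\end{equation}

\smallskip
\emph{Step 2.} Suppose that $\cE$ is not $a$--semistable. Let $\delta_r$ be the supremum of $d_{u,w}(\cF)$ over $(u,w)\in\cP$ and saturated $\cF$ of rank $r$, and let $\delta=\max_r\delta_r$. By \eqref{E:a2} and Lemma \ref{L:bdd}, we have $0<\delta<\infty$. Let $r$ be the largest rank with $\delta_r=\delta$. Since $\delta_0=\delta_e=0$, we have $0<r<e$. Choose $\e>0$ such that $\delta_{r'}<\delta-2\e$ for all $r'>r$.

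Say that a saturated subsheaf $\cF$ of rank $r$ is \emph{extremal} for $(u,w)\in\cP$ if $d_{u,w}(\cF)>\delta-\e$. Each pair has at most one extremal subsheaf. Indeed, the saturated sum of two distinct ones would have rank greater than $r$. By \eqref{E:super}, its normalized degree would exceed $2(\delta-\e)-\delta=\delta-2\e$.

\smallskip
\emph{Step 3.} By Lemma \ref{L:dense}, some axis $(u,u')$, of an element $g$, has an extremal subsheaf $\cF$. By uniqueness, $g\cF=\cF$. By Lemma \ref{L:end}, $\cF$ is extremal for every pair in $\cP$ that has $u$ as one of its members.

Let $\gamma\in\Gamma$ satisfy $q(u,\gamma u)\ne0$. Then both $\cF$ and $\gamma\cF$ are extremal for $(u,\gamma u)$, so $\gamma\cF=\cF$. For an arbitrary $\gamma\in\Gamma$, use \eqref{E:gen} and \S\ref{S:tech}(ii) to find $\eta\in\Gamma^\circ$ with $q(u,\eta u)\ne0$ and $q(\gamma u,\eta u)\ne0$. Then $\eta$ and $\gamma^{-1}\eta$ both preserve $\cF$, and so does $\gamma$. Thus $\cE$ is not irreducible. \qed

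\subsection{Proof of Corollary \ref{C:flat}}\label{S:prfflat}

Let $\cE$ be irreducible of rank $e$. Its discriminant $\Delta(\cE)$ is an invariant linear form on $N$ (\S\ref{A:sheaf}). So $\Delta(\cE)\cdot a=0$, by \eqref{E:lin}. In order to apply the flatness criterion of \S\ref{A:sheaf}, we must replace $a$ by a rational class.

Let $\cQ_i$ be the factors of a Jordan--H\"older filtration of $\cE$ with respect to $a$. Write $r_i$ for their ranks, and set $\xi_{ij}=c_1(\cQ_i)/r_i-c_1(\cQ_j)/r_j$. Then
\[
 \frac{\Delta(\cE)}{e}=\sum_i\frac{\Delta(\cQ_i)}{r_i}-\frac1e\sum_{i<j}r_ir_j\,\xi_{ij}^2 .
\]
Each $\cQ_i$ is $b$--stable for all $b$ in a neighborhood of $a$. So $\Delta(\cQ_i)\cdot b\ge0$ for the rational $b$ in this neighborhood, and hence for all of them. Since $\xi_{ij}\cdot a^2=0$, the Hodge index theorem gives $\xi_{ij}^2\cdot a\le0$, with equality only if $\xi_{ij}=0$.

It follows that all $\xi_{ij}=0$ and all $\Delta(\cQ_i)\cdot a=0$. A linear form that vanishes at $a$ and is nonnegative near $a$ is zero. Hence $\Delta(\cE)=0$. Moreover, for rational $b$ near $a$, the sheaf $\cE$ is an iterated extension of $b$--stable sheaves of the same slope, so it is $b$--semistable. The criterion now applies. \qed

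\section{The canonical class}\label{S:can}

We first show that \eqref{E:hyp} is impossible. The non-projective case of Theorem \ref{T:K} then follows from Lemma \ref{L:fixed}.

\subsection{Extremal contractions}

Assume that $X$ is projective and that \eqref{E:hyp} holds. Then $K$ is a nonzero invariant class, so it is not nef (Lemma \ref{L:fixed}). Let $\phi:Y\to Y'$ be the contraction of a $K$--negative extremal ray. Let $C$ be a rational curve contracted by $\phi$, so that $K\cdot C<0$ (\S\ref{A:mmp}).

\begin{lemma}\label{L:small}
The morphism $\phi$ is birational and contracts no divisor. In particular, $Y$ is singular.
\end{lemma}

\begin{proof}
Otherwise there is an irreducible surface $S\subset Y$ with $\dim\phi(S)\le1$. The subspace $\phi^*N^1(Y')_\bR$ has codimension one in $N$, and its image in $N^1(S)_\bR$ has dimension at most one. So the quadratic form $x\mapsto S\cdot x^2$ on $N$ has rank at most two. Its zero set is therefore a union of at most two linear subspaces. This zero set contains $\Gamma^\circ v$, so by \S\ref{S:tech}(ii) it contains the span of $\Gamma^\circ v$. But that span contains an ample class, a contradiction. The last assertion is Mori's theorem (\S\ref{A:mmp}).
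\end{proof}

\subsection{The tangent sheaf}

\begin{lemma}\label{L:irr}
The tangent sheaf $\cT_Y$ is irreducible.
\end{lemma}

\begin{proof}
Let $p$ be a singular point of $Y$, uniformized by a ball $B\subset V=\bC^3$. The stabilizer of $p$ has finite index in $\Gamma$. Its lifts to $(B,0)$ form an infinite Kazhdan group of germs, to which Lemma \ref{L:germ} applies.

An invariant saturated subsheaf of rank two is given on $(B,0)$ by a $1$--form, whose coefficients have no common factor and which is unique up to a unit. Its leading term is a nonzero $\SL(V)$--invariant element of $\Sym^dV^*\otimes V^*$ for some $d\ge0$. There is no such element.

An invariant saturated subsheaf $\cF$ of rank one is generated on $(B,0)$ by a vector field $\vartheta$. Its leading term is an invariant element of $\Sym^dV^*\otimes V$. So $d=1$, and the leading term is a multiple of the Euler field. Thus the components of $\vartheta$ are local coordinates. The sheaf $\mathcal M=\cO_B^3/\cO_B\vartheta$ is then reflexive of rank two, and needs three generators at $0$.

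On the other hand, $(\cT_Y/\cF)^{**}$ is irreducible, by the rank two case. By Corollary \ref{C:flat} it is projectively flat on $Y_{\mathrm{reg}}$. Since $B\setminus\{0\}$ is simply connected, $\mathcal M\cong L\oplus L$ there, for a line bundle $L$. Taking direct images under the inclusion in $B$, we see that $\mathcal M$ is a sum of two reflexive sheaves of rank one. So it is locally free, a contradiction.
\end{proof}

\begin{proposition}\label{P:proj}
If $X$ is projective, then \eqref{E:hyp} is false.
\end{proposition}

\begin{proof}
Assume \eqref{E:hyp}. By Lemma \ref{L:irr} and Corollary \ref{C:flat}, $\cT_Y$ is projectively flat on $Y_{\mathrm{reg}}$. Let $n>0$ be divisible by the orders of all the local groups $\mu_k$. These groups act by scalars, so the sheaves
\[
 \cS_n=(\Sym^{3n}\Omega^1_Y)^{**}\qquad\hbox{and}\qquad\cV_n=\cS_n\otimes\cO_Y(-nK)
\]
are locally free on $Y$. The second is associated with a representation of $\PGL_3(\bC)$, so it is flat on $Y_{\mathrm{reg}}$.

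The flat structure extends to $Y$. To see this, pull $\cV_n$ back to a uniformizing ball $B$. On $B\setminus\{0\}$ it has a flat frame, which extends to a frame on $B$ by Hartogs' theorem. Evaluation at $0$ identifies the space of flat sections with the fiber, on which $\mu_k$ acts trivially. So the flat frame descends to $B/\mu_k$.

Let $\nu:\bP^1\to C$ be the normalization. The flat bundle $\nu^*\cV_n$ is trivial. Hence $\nu^*\cS_n$ is a sum of line bundles of degree $nK\cdot C<0$, and
\begin{equation}\label{E:van}
 H^0(\bP^1,\nu^*\cS_n)=0 .
\end{equation}

Now pull back by $\phi$ a nonzero function that is regular near the point $\phi(C)$ and vanishes there. We get a nonzero function $t$ on a neighborhood of $C$ that vanishes along $C$. Replacing $t$ by a power, we may assume that its multiplicity at a general point of $C$ is $3n$, with $n$ as above.

In any uniformizing chart, the partial derivatives of $t$ of order $3n$ form an invariant symmetric tensor, that is, a local section of $\cS_n$. All derivatives of lower order vanish along $C$. So the restriction of this tensor to $C$ does not depend on the coordinates. These local sections therefore glue to a nonzero section of $\nu^*\cS_n$, contradicting \eqref{E:van}.
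\end{proof}

\subsection{Proof of Theorem \ref{T:K}}\label{S:K}

If $X$ is projective, then $\Gamma v\subset\ker q$ by Proposition \ref{P:proj}, and we are done. Assume that $X$ is not projective.

Suppose first that $X$ is not uniruled. Then $K_X$ is pseudo-effective (\S\ref{A:mmp}). Let $K_X=P+D$ be its divisorial Zariski decomposition (\S\ref{A:pos}). Both the modified nef class $P$ and the divisor $D$ are invariant. So $D$ is supported on $Z$, and $P\cdot a=0$ by Lemma \ref{L:fixed}. The class $K_X-K$ is also supported on $Z$, and $a|_Z=0$. Therefore $K\cdot a^2=P\cdot a^2=0$.

It remains to see that $X$ cannot be uniruled. If it is, the base of its rational quotient $r:X\dashrightarrow S$ is a K\"ahler surface with a nonzero holomorphic $2$--form (\S\ref{A:mmp}). Take $S$ minimal. Then $\Gamma$ acts on $S$ by automorphisms, and $r$ is equivariant. The action on $H^2(S,\bR)$ is finite (\S\ref{A:T}), so there is an invariant K\"ahler class $\beta$.

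Resolve $r$ by a modification $\sigma:X'\to X$ and a morphism $r':X'\to S$, with $X'$ K\"ahler. The class $P=\sigma_*r'^*\beta$ is modified nef and invariant. Let $b$ be a big finite sum of elements of $\Gamma v$. Lemma \ref{L:fixed} gives
\[
 r'^*\beta\cdot(\sigma^*b)^2=P\cdot b^2=0 .
\]
This is impossible, since $r'^*\beta$ is nef and nonzero, while $\sigma^*b$ is nef and big (\S\ref{A:pos}). \qed

\section{Recovering the torus}\label{S:torus}

We now show that $Y$ is flat, identify the torus that covers it, and deduce the results stated in the introduction.

\subsection{Flatness}\label{S:flat}

Let $a$ be a finite sum of elements of $\Gamma v$ that is a K\"ahler class on $Y$. By Theorem \ref{T:K} and \eqref{E:lin},
\[
 K\cdot a^2=0,\qquad K^2\cdot a=0,\qquad c_2(Y)\cdot a=0,
\]
where $c_2(Y)$ is the orbifold Chern class. The first two equations and the Hodge index theorem give $K=0$. By \S\ref{A:orb}, $Y=T/F$ as an orbifold. Here $T$ is a compact complex torus, and $F$ is a finite group that contains no translations other than the identity.

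The group $F$ acts freely outside a finite set. So the universal cover of $Y_{\mathrm{reg}}$ is the complement of a discrete subset of $\bC^3$. An automorphism of $Y$ lifts to this cover, and extends to $\bC^3$ by Hartogs' theorem. The lift normalizes the deck group, and hence its characteristic subgroup of translations. So it induces an automorphism of $T$, which is affine.

The lifts of $\Gamma$ to $T$ form an extension $\tilde\Gamma$ of $\Gamma$ by $F$. This is a Kazhdan group, and so is its group $G$ of linear parts. The group $G$ is infinite, since it expands the pull-back of $v$ to $T$. By Lemma \ref{L:germ}, its Zariski closure contains $\SL_3(\bC)$.

\subsection{The groups $F$ and $G$}\label{S:FG}

A subgroup of finite index in $G$ centralizes the linear part of $F$. By Schur's lemma that linear part is scalar, say $\mu_m$. If $m>1$, a generator of $F$ has a fixed point, which we take as the origin of $T$. A generator $\zeta$ of $\mu_m$ has trace $3(\zeta+\bar\zeta)$ on $H_1(T,\bZ)$. So $m\in\{1,2,3,4,6\}$.

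Let $R\subset\mathrm{End}(T)\otimes\bQ$ be the algebra generated by $G$. Then $R_\bR$ is a real subalgebra of $M_3(\bC)$, and it spans $M_3(\bC)$ over $\bC$ by Burnside's theorem. The intersection $R_\bR\cap iR_\bR$ is an ideal of $M_3(\bC)$. So $R_\bR$ is either $M_3(\bC)$ or a real form of it. Thus $R$ is central simple of degree $3$ over a field $k$, which is imaginary quadratic or equal to $\bQ$.

A division algebra of dimension $18$ or $9$ over $\bQ$ cannot act on $H_1(T,\bQ)\cong\bQ^6$. Hence
\begin{equation}\label{E:R}
 R\cong M_3(k),
\end{equation}
and $T$ is isogenous to the cube of an elliptic curve.

\subsection{Proof of Theorem \ref{T:main}}\label{S:main}

If (a) fails, then \eqref{E:star} holds (\S\ref{A:aut}). By Theorem \ref{T:model} and \S\S\ref{S:flat}--\ref{S:FG}, $X$ is the blow-up of $T/\mu_m$ along a finite invariant set $\Sigma$ containing the singular points. Suppose that $\Sigma$ is nonempty. Its preimage $\tilde\Sigma\subset T$ contains the origin if $m>1$, and we can arrange this when $m=1$.

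A subgroup of finite index in $\tilde\Gamma$ fixes $\tilde\Sigma$ pointwise. It acts linearly and fixes no nonzero tangent vector at the origin. So its fixed locus is a finite subgroup of $T$, and $\tilde\Sigma$ consists of torsion points. This proves (b). In case (b) the group $\Gamma$ acts on $H^2(T,\bR)^{F}\supset H^{1,1}(T,\bR)$ through an infinite group, so (a) and (b) exclude each other.

Conversely, let $X$ be a Kummer threefold. A subgroup of finite index in $\SL_3(\bZ)$ acts on $T$, commutes with $\mu_m$, and fixes the torsion points above $\Sigma$. It acts on $X$ as in (b). \qed

\subsection{Proofs of the corollaries}\label{S:cor}

\begin{proof}[Proof of Corollary \ref{C:group}]
Kummer threefolds are projective. The elements of $\tilde\Gamma$ that act trivially on $H_1(T,\bZ/3\bZ)$ form a subgroup of finite index. It meets $F$ trivially, so it embeds in $\Gamma$. The kernel of its linear part consists of translations. By \eqref{E:R}, the image lies in the unit group of an order of $M_3(k)$, and this unit group is commensurable with $\SL_3(\cO_k)$. Passing to a smaller subgroup of finite index gives the result.
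\end{proof}

\begin{proof}[Proof of Corollary \ref{C:CY}]
Here $\Aut^0(X)$ is trivial, so an infinite Kazhdan group falls under Theorem \ref{T:main}(b). Since $X$ is simply connected, $m>1$. By adjunction, every plane in $X$ has normal bundle $\cO(-3)$. So $m=3$, and no smooth point is blown up. The lattice of $T$ is a torsion-free module over the principal ideal domain $\bZ[e^{2\pi i/3}]$, whence $T\cong E^3$. Conversely, $\SL_3(\bZ)$ acts faithfully on Beauville's threefold.
\end{proof}

\appendix

\section{Background}

We state here the results from the literature in the form in which they are used. For \S\ref{A:T} a general reference is \cite{BHV}; for \S\ref{A:sheaf} see \cite{HL}; and for \S\ref{A:mmp} see \cite{KM}.

\subsection{Property (T)}\label{A:T}

Kazhdan groups are finitely generated. The class is closed under quotients, subgroups of finite index, and extensions with finite kernel. A Kazhdan group has the following properties.
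\begin{enumerate}
\item[(T1)] Every virtually solvable quotient is finite.
\item[(T2)] Every homomorphism to $\PGL_2(\bC)$ has finite image.
\item[(T3)] Every homomorphism to $\mathrm O(1,n)$ has relatively compact image.
\end{enumerate}
For (T1) and (T3) see \cite{BHV}. Property (T2) holds because countable subgroups of $\SL_2(\bC)$ have the Haagerup property \cite{GHW}.

Consequently, a Kazhdan group acting on a compact K\"ahler surface $S$ has finite image in $\GL(H^2(S,\bR))$, cf.~\cite{Can11}. Indeed, it is bounded on $H^{1,1}$ by (T3), it is unitary on $H^{2,0}$, and it preserves the integral lattice.

\subsection{Automorphism groups}\label{A:aut}

Let $M$ be a compact K\"ahler manifold. By \cite{Fuj,Lie}, $\Aut^0(M)$ has finite index in the stabilizer of any K\"ahler class. Moreover, $\Aut^0(M)$ is an extension of a compact torus by a connected linear algebraic group $L$, its \emph{linear part}. The $L$--orbits are Zariski open in their closures, which are analytic, and a compact $L$--orbit is a flag variety.

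\subsection{Positive classes}\label{A:pos}

A linear map that preserves a closed convex cone, with nonempty interior and containing no line, has an eigenvector in the cone whose eigenvalue is the spectral radius \cite{Bir}.

Let $X$ be a compact K\"ahler threefold. The Hodge index theorem says that $Q_\omega$ is Lorentzian, of signature $(1,h^{1,1}-1)$, for every K\"ahler class $\omega$. It also holds on K\"ahler orbifolds. In particular, nonzero nef classes $x,y$ with $Q_\omega(x,y)=0$ are proportional.

A class is \emph{modified nef} if it is a limit of classes $\sigma_*\omega'$, where $\sigma:X'\to X$ is a modification and $\omega'$ is a K\"ahler class. By the projection formula, $Q_P$ has at most one positive eigenvalue when $P$ is modified nef. Every pseudo-effective class is canonically the sum of a modified nef class and the class of an effective real divisor; this is the \emph{divisorial Zariski decomposition} \cite{Bou}.

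If $a$ is nef and big, then $a-\e\omega$ is pseudo-effective for small $\e>0$ \cite{DP}. Hence $b\cdot a^2\ge\e^2\,b\cdot\omega^2>0$ for every nef $b\ne0$. Let $\Null(a)$ be the union of the irreducible subvarieties $V$ of positive dimension with $a^{\dim V}\cdot V=0$. By Collins and Tosatti \cite{CT}, together with \cite{Bou}, $\Null(a)$ is a proper analytic subset, and $a$ contains a K\"ahler current that is smooth outside it.

\subsection{Orbifolds}\label{A:orb}

Let $S$ be a smooth compact hypersurface with negative normal bundle $L$. If $H^1(S,\cT_S\otimes L^{-j})=H^1(S,L^{-j})=0$ for all $j\ge1$, then a neighborhood of $S$ is isomorphic to a neighborhood of the zero section of $L$ \cite{Gra}. This applies to $S=\bP^2$.

Let $Y$ be a compact K\"ahler orbifold of dimension three with $c_1(Y)=0$ in real cohomology. By Yau's theorem, each K\"ahler class $a$ contains a Ricci-flat metric; see \cite{Cam2} for the orbifold case. The number $c_2(Y)\cdot a$ is a positive multiple of the squared $L^2$--norm of the curvature. If it vanishes, then $Y$ is flat, and is the quotient of $\bC^3$ by a crystallographic group \cite[Chapter III.$\mathcal G$]{BH}. By Bieberbach's theorem, the translations form a lattice, which is a characteristic subgroup of finite index.

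\subsection{Semistable sheaves}\label{A:sheaf}

Let $Y$ be as in \S\ref{S:ss}. A curve class is \emph{movable} if it is nonnegative on effective divisors. Slope stability with respect to such classes is developed in \cite[\S\S2--3]{GKP16}. For an ample class $a$, ``$a$--stable'' refers to $a^2$, which is an interior point of the movable cone. We use the following facts from that paper, for a torsion-free sheaf $\cE$.
\begin{enumerate}
\item[(a)] There is a unique Harder--Narasimhan filtration, and a semistable sheaf has a Jordan--H\"older filtration.
\item[(b)] There is an ample class $D$ such that $\xi(\cF)\cdot\alpha\le D\cdot\alpha$ for all $\cF\subset\cE$ and all movable $\alpha$.
\item[(c)] Stability is an open condition in the interior of the movable cone.
\end{enumerate}

The \emph{discriminant} of a torsion-free sheaf of rank $e$ is $\Delta(\cE)=2e\,c_2(\cE)-(e-1)c_1(\cE)^2$. It is a linear form on $N$. Since the singularities of $Y$ are isolated, its value on a very ample class is computed on a general member of the linear system, which is a smooth surface in $Y_{\mathrm{reg}}$. For reflexive sheaves it therefore agrees with the discriminant defined by $\bQ$--Chern classes.

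Let $h$ be an ample divisor and let $\cE$ be $h$--semistable. Then $\Delta(\cE)\cdot h\ge0$, by Flenner's restriction theorem and Bogomolov's inequality \cite{HL}. The flatness criterion of Greb, Kebekus and Peternell \cite[Proposition 1.6]{GKP22} says that if $\cE$ is also reflexive and $\Delta(\cE)\cdot h=0$, then $\cE|_{Y_{\mathrm{reg}}}$ is locally free and \emph{projectively flat}. That is, its projectivization is defined by a representation $\pi_1(Y_{\mathrm{reg}})\to\PGL_e(\bC)$.

\subsection{Rational curves}\label{A:mmp}

Let $Y$ be a projective $\bQ$--factorial klt variety whose canonical class is not nef. It has a $K$--negative extremal ray, spanned by a rational curve. The ray is contracted by a morphism $\phi:Y\to Y'$ with connected fibers onto a normal projective variety, whose Picard number is one less than that of $Y$ \cite[\S3]{KM}. If $Y$ is a smooth threefold and $\phi$ is birational, then $\phi$ contracts a divisor \cite{Mor}.

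A compact K\"ahler threefold that is not uniruled has pseudo-effective canonical class \cite{Bru}. A uniruled one has a \emph{rational quotient} $X\dashrightarrow S$, which is canonical up to bimeromorphic equivalence \cite{Cam1}. Its general fiber is rationally connected, and $S$ may be taken to be a K\"ahler manifold of dimension at most two. Every holomorphic form on $X$ comes from $S$. If $X$ is not projective, then $H^{2,0}(X)\ne0$ by Kodaira's theorem, so $S$ is a surface with $H^{2,0}(S)\ne0$.

\end{document}
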